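# Primes of a number field in arithmetic progressions to large moduli

Claude

*Autonomous unpublished manuscript*

**Abstract:** We show that the prime elements of an arbitrary number field are equidistributed in arithmetic progressions, on average, beyond the square-root barrier. For a fixed residue class, and primes of norm about $x$, the moduli may have norm up to $x^{5/8-\varepsilon}$ if they carry triply well-factorable weights, and up to $x^{7/13-\varepsilon}$ if they carry well-factorable weights. The first exponent equals the best one known for the rational primes. The proof combines the dispersion method with a lattice point count averaged over the level, and does not use the Kuznetsov formula.

## 1. Introduction

In [16] Mitsui extended the Siegel–Walfisz theorem to the prime elements of a number field. Let $F$ be a number field of degree $n$, with ring of integers $\mathfrak O$, and put $V=F\otimes\mathbb R$. Fix a bounded convex open set $\Omega\subset V$ and a non-zero $a\in\mathfrak O$. For an ideal $\mathfrak d$ coprime to $a$, let

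$$E(x;\mathfrak d)=\sum_{\substack{\rho\in\mathfrak O\cap x^{1/n}\Omega\\ \rho\equiv a\bmod\mathfrak d}}\Lambda(\rho)-\frac1{\varphi(\mathfrak d)}\sum_{\rho\in\mathfrak O\cap x^{1/n}\Omega}\Lambda(\rho),\tag{1.1}$$

where $\Lambda(\rho)$ is the von Mangoldt function of the ideal $\rho\mathfrak O$, and $\Lambda(0)=0$. Writing $|\mathfrak d|$ for the norm of $\mathfrak d$, we ask for which exponents $\theta$ and weights $\lambda$ one has, for every $A>0$,

$$\sum_{\substack{|\mathfrak d|\le x^\theta\\(\mathfrak d,a)=1}}\lambda(\mathfrak d)E(x;\mathfrak d)\ll x(\log x)^{-A}.\tag{1.2}$$

Huxley [12] proved a Bombieri–Vinogradov theorem with exponent $1/2$ for prime ideals in ray classes. For prime elements in boxes, Hinz [10] obtained every $\theta<1/2$ when $F$ is totally real, and every $\theta<1/(r_2+5/2)$ when $F$ has $r_2$ complex places; see [4, Theorem 2.7]. The exponent $1/2$ is also the limit of a direct application of the Generalised Riemann Hypothesis.

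For $F=\mathbb Q$ this limit has been passed for weights of the kind occurring in sieve methods. Call $\lambda$ *$j$-fold well-factorable of level $D$* if, whenever $D=D_1\cdots D_j$ with all $D_i\ge1$, one can write $\lambda=\lambda_1*\cdots*\lambda_j$, where $|\lambda_i|\le1$ and $\lambda_i$ is supported on ideals of norm at most $D_i$. For $j=2$ and $j=3$ one says *well-factorable* and *triply well-factorable*.

For well-factorable weights over $\mathbb Q$, Fouvry and Iwaniec [7] obtained (1.2) for $\theta<9/17$, and Bombieri, Friedlander and Iwaniec [2] for $\theta<4/7$. For triply well-factorable weights, Maynard [15] obtained $\theta<3/5$, Lichtman [14] obtained $\theta<66/107$, and Pascadi [17] obtained $\theta<5/8$. These results rest on the bounds of Deshouillers and Iwaniec [5] for sums of Kloosterman sums. Pascadi also needs two further large sieve inequalities for exceptional Maass forms, one his own and one due to Watt [19].

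To our knowledge, the literature contains no such result with $\theta>1/2$ for any field $F\neq\mathbb Q$, even for $\mathbb Q(i)$. Our main theorem covers every number field.

**Theorem 1.** *Let $F$, $\Omega$ and $a$ be as above, and let $A,\varepsilon>0$. Suppose that either*

(i) *$\theta=5/8-\varepsilon$ and $\lambda$ is triply well-factorable of level $x^\theta$, or*

(ii) *$\theta=7/13-\varepsilon$ and $\lambda$ is well-factorable of level $x^\theta$.*

*Then (1.2) holds, with an implicit constant depending only on $F,\Omega,a,A$ and $\varepsilon$.*

For $F=\mathbb Q$, part (i) is Pascadi's theorem and part (ii) is weaker than the theorem of [2].

We deduce Theorem 1 from a bilinear estimate, whose statement needs some notation. Put $\mathcal L=\log x$. We write $U\lesssim U'$ for $U\ll\mathcal L^{O(1)}U'$, and $U\approx U'$ for $U\lesssim U'\lesssim U$. For an archimedean place $v$, let $|\cdot|_v$ be the usual modulus on $F_v=\mathbb R$ or $\mathbb C$. An element $\xi\in V$ has *size $T$* if $|\xi|_v\approx T^{1/n}$ for all $v$, and *size at most $T$* if $|\xi|_v\lesssim T^{1/n}$ for all $v$.

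Let $z=\exp(\sqrt{\mathcal L})$ and $y=\mathcal L^{A_1}$, where $A_1>0$ is any constant. The exponents implicit in $\lesssim$ never depend on $A_1$. An ideal is *rough* if all its prime factors have norm greater than $z$, and *friable* if none has. Put

$$u(\rho;\mathfrak d)=1_{\mathfrak d\mid\rho-a}-\frac1{\varphi(\mathfrak d)}\sum_{\substack{\chi\bmod\mathfrak d\\|\operatorname{cond}\chi|\le y}}\chi(\rho)\overline{\chi(a)},\tag{1.3}$$

where $\chi$ runs over characters of $(\mathfrak O/\mathfrak d)^\times$, extended by zero. The sum has $O(y^2)$ terms.

**Theorem 2.** *Fix $\delta>0$ and a fractional ideal $\mathfrak m$. Let $MN=x$, and let $R,B,C\ge1$ satisfy*

$$R\le Nx^{-\delta},\qquad N^2B^2C\le x^{1-\delta},\qquad N^2B^2C^5\le x^{2-\delta}.\tag{1.4}$$

*Let $\lambda=\lambda_1*\lambda_2*\lambda_3$, where the three factors are bounded by $1$ and supported on ideals of norm at most $R$, $B$ and $C$ respectively. Let $\alpha(\mu)\lesssim\tau(\mu\mathfrak m^{-1})^{O(1)}$ be supported on elements $\mu\in\mathfrak m$ of size $M$. Let $\beta(\nu)\lesssim\tau(\nu\mathfrak m)^{O(1)}$ be supported on elements $\nu\in\mathfrak m^{-1}$ of size $N$ for which $\nu\mathfrak m$ is rough. Then*

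$$\sum_{(\mathfrak d,a)=1}\lambda(\mathfrak d)\sum_{\mu,\nu}\alpha(\mu)\beta(\nu)u(\mu\nu;\mathfrak d)\lesssim xy^{-1/2}.\tag{1.5}$$

**Remarks 3.** Our arrangement of the dispersion method, with two applications of the Cauchy–Schwarz inequality, follows [2] and [15]. The subtraction of characters of small conductor comes from Drappeau [6], and the treatment of small prime factors of the modulus follows [18].

The usual next step would be to complete the sums and apply the Kuznetsov formula. We instead interpret the dispersion sum as a count of lattice vectors with given determinant. The idea of replacing the Kuznetsov formula by a spectral gap and two $L^2$ estimates, each obtained by counting, is due to Grimmelt and Merikoski [8]. They suggest there that it should apply to primes in progressions, and our Lemma 9(b) is a number field version of a count in their introduction. The idea of offsetting exceptional eigenvalues by an average over the level goes back to [5].

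Our main new estimate is Lemma 15, in which that average is carried out with the divisor bound. The only automorphic input is the bound of Blomer and Brumley [1] towards the Ramanujan conjecture. Any exponent below $1/6$ could replace their $7/64$.

Section 2 collects facts about $F$, and Section 3 deduces Theorem 1 from Theorem 2. Section 4 contains lemmas on $SL_2(V)$. In Section 5 we reduce Theorem 2 to a mean square estimate, which we prove in Section 6.

**Further notation.** Throughout, $x$ is sufficiently large. We write $\tau$ and $\mu_F$ for the divisor and Möbius functions on ideals, $d_v=[F_v:\mathbb R]$, $\mathrm e(t)=e^{2\pi it}$ and $\langle\xi\rangle=1+\max_v|\xi|_v$. The notation $|\mathfrak d|\sim D$ means $D\le|\mathfrak d|<2D$. The trace dual of a fractional ideal $\mathfrak a$ is $\mathfrak a^*$, so that $|\mathfrak a^*|\asymp|\mathfrak a|^{-1}$.

A function on $V$ is *admissible* if it is smooth, is supported on elements of size $1$, and has every derivative (including that of order zero) $\lesssim1$. A quantity is *negligible* if it is $O(xz^{-c})$ for some fixed $c>0$. We may assume that $\delta$ is small, and we always take $\eta=\delta/100$.

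## 2. Essential facts about the field

Fix a set $\mathcal J$ of representatives of the ideal classes. By Dirichlet's unit theorem, each ideal has a representation

$$\mathfrak d=d\,\mathfrak j,\qquad\mathfrak j\in\mathcal J,\qquad|d|_v\asymp|\mathfrak d|^{1/n}\ \text{ for all }v.\tag{2.1}$$

We fix one such representation for each $\mathfrak d$.

**Lemma 4.** *Let $\mathfrak a$ be a fractional ideal, let $\mathcal B=\{\xi\in V:|\xi|_v\le t_v\text{ for all }v\}$, and put $T=\prod_vt_v^{d_v}$.*

(a) *Any translate of $\mathcal B$ contains $O(1+T/|\mathfrak a|)$ points of $\mathfrak a$, and $\mathcal B$ itself contains $O(T/|\mathfrak a|)$ non-zero points of $\mathfrak a$.*

(b) *If all $t_v\le x^{O(1)}$ and $|\mathfrak a|\ge x^{-O(1)}$, then $\mathcal B$ contains $\lesssim1$ generators of $\mathfrak a$.*

(c) *If $\psi$ is admissible and $|\mathfrak a|\le Tx^{-\eta}$, then for every $\xi_0\in V$,*

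$$\sum_{\xi\in\xi_0+\mathfrak a}\psi(\xi/T^{1/n})=\frac{T}{\operatorname{vol}(V/\mathfrak a)}\Big(\int_V\psi+O(x^{-100})\Big).$$

*Proof.* A non-zero element of $\mathfrak a$ has norm at least $|\mathfrak a|$ in absolute value. Subdividing the box therefore gives (a). Part (b) holds because the logarithmic embedding of the unit group is discrete and has finite kernel. Part (c) follows from Poisson summation and (a), applied to $\mathfrak a^*$. ∎

By (b) and the standard estimate for ideals, $\sum\tau(\rho)^j\lesssim x$ for each fixed $j$, the sum being over non-zero $\rho\in\mathfrak O$ of size at most $x$. We use this without comment.

**Lemma 5 (Mitsui).** *Let $\chi$ be a non-principal character to a modulus of norm $\lesssim1$, and let $W$ be admissible and supported in a fixed ball. Then, for every $A$,*

$$\sum_\rho W(\rho/x^{1/n})\Lambda(\rho)\chi(\rho)\ll x\mathcal L^{-A}.$$

*Proof.* Mitsui's theorem [16], in the form given in [13, §1.2], yields this uniformly when $W$ is the indicator of a convex open subset of the ball. Approximate $W$ by a step function on cubes of side $\mathcal L^{-A'}$, with $A'$ large. ∎

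**Lemma 6 (the large sieve).** *Fix a fractional ideal $\mathfrak a$. Let $Q,T\ge1$, and let $c\in F^\times$ be such that $c\mathfrak a$ is coprime to every ideal of norm at most $Q$. If $f$ is supported on elements of $\mathfrak a$ of size at most $T$, then*

$$\sum_{|\mathfrak f|\le Q}\frac{|\mathfrak f|}{\varphi(\mathfrak f)}\sum_{\substack{\chi\bmod\mathfrak f\\ \text{primitive}}}\Big|\sum_\xi f(\xi)\chi(c\xi)\Big|^2\lesssim(Q^2+T)\sum_\xi|f(\xi)|^2.$$

*Proof.* This is Huxley's inequality [11] for the lattice $\mathfrak a$. The map $\xi\mapsto c\xi$ identifies $\mathfrak a/\mathfrak f\mathfrak a$ with $\mathfrak O/\mathfrak f$. Gauss sums then reduce the claim to the corresponding one for additive characters of $\mathfrak a$ with conductor of norm at most $Q$. These correspond to points of $V/\mathfrak a^*$ at mutual distance $\gg Q^{-2/n}$, to which the $n$-dimensional large sieve of [11] applies. ∎

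The next bound follows by multiplicativity from the local estimates of [3, Proposition 9].

**Lemma 7 (the Weil–Estermann bound).** *Let $e_1,e_2$ be additive characters of $\mathfrak O/\mathfrak d$, where $e_1$ has conductor $\mathfrak d\mathfrak g^{-1}$. Then*

$$\sum_{s\in(\mathfrak O/\mathfrak d)^\times}e_1(s)e_2(s^{-1})\ll|\mathfrak d|^{1/2+o(1)}|\mathfrak g|^{1/2}.$$

**Lemma 8.** *Fix $j$ and $c>0$. The sum of $\tau(\mathfrak d)^j\tau(\rho)^j|u(\rho;\mathfrak d)|$ over $|\mathfrak d|\le x$, $(\mathfrak d,a)=1$ and $\rho\in\mathfrak O$ of size $x$ is negligible under each of the following restrictions:*

(a) *$\rho$ lies in a given set of $O(xz^{-c})$ elements;*

(b) *$\rho$ has a friable divisor of norm greater than $x^\eta$;*

(c) *$\mathfrak d$ has such a divisor.*

*Proof.* We have $|u(\rho;\mathfrak d)|\le1_{\mathfrak d\mid\rho-a}+O(y^2/\varphi(\mathfrak d))$, so (a) follows from the Cauchy–Schwarz inequality. Rankin's method, with exponent $1/\log z$, gives

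$$\sum_{\substack{\mathfrak e\text{ friable}\\|\mathfrak e|>x^\eta}}\frac{\tau(\mathfrak e)^j}{\varphi(\mathfrak e)}\lesssim z^{-\eta}.\tag{2.2}$$

With Lemma 4(a), this reduces (b) to (a). In (c), the terms with $\mathfrak d\mid\rho-a$ reduce to (a) in the same way, and the terms $y^2/\varphi(\mathfrak d)$ are bounded by (2.2). ∎

## 3. Deduction of Theorem 1 from Theorem 2

A well-factorable or triply well-factorable weight of a given level is also one of any larger level. We may therefore assume that $\varepsilon\le1/100$. Put $\kappa=\varepsilon/10$ and $\delta=\kappa/2$, and note that $|\lambda|\le\tau^2$.

For a large constant $A_0$, choose an admissible $W$ with $0\le W\le1$, supported in a fixed ball, that agrees with $1_\Omega$ outside $O(\mathcal L^{(n-1)A_0})$ cubes of side $\mathcal L^{-A_0}$. These cubes cover the boundary of $\Omega$ and the parts of $\Omega$ near the subspaces $\xi_v=0$. By Lemma 4(a), replacing $1_\Omega$ by $W$ changes the sum in (1.2) by $O(x\mathcal L^{-A})$.

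For a function $f$ on ideals, put

$$S(f)=\sum_{(\mathfrak d,a)=1}\lambda(\mathfrak d)\sum_\rho W(\rho/x^{1/n})f(\rho)u(\rho;\mathfrak d).$$

Lemma 5 disposes of the non-principal characters in (1.3). The $\lesssim1$ elements $\rho$ with $\Lambda(\rho)\ne0$ that are not coprime to a given $\mathfrak d$ are harmless. It is therefore enough to prove that

$$S(\Lambda)\lesssim xy^{-1/2},\tag{3.1}$$

and then to take $A_1$ large.

By Lemma 8(a) we may multiply $\Lambda$ by the indicator of the rough ideals, which is completely multiplicative. Apply Heath-Brown's identity [9] on the ideals of $\mathfrak O$, with the Möbius variables restricted to norms $\lesssim x^{1/14}$, and partition each norm smoothly into dyadic ranges. This leaves $\lesssim1$ sums $S(f_1*\cdots*f_s)$ with $s\le28$. Here $f_i\lesssim1$ is supported on rough ideals of norm $\asymp N_i$, where $N_i\ge1$ and $\prod N_i\approx x$.

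Define $\sigma_i\ge0$ by $N_i=(\prod_jN_j)^{\sigma_i}$, so that $\sum\sigma_i=1$. If $\sigma_i>1/13$, then on rough ideals

$$f_i(\mathfrak a)=h_i(|\mathfrak a|/N_i),\tag{3.2}$$

where $h_i$ is smooth, is supported in $[1/2,2]$, and has derivatives $O(\mathcal L)$.

Let $I=[\kappa,1/3]$ in case (i), and $I=[\kappa,1/13]\cup[3/13,6/13]$ in case (ii). We claim that one of the following holds:

(A) some subsum of the $\sigma_i$ lies in $I$;

(B) some $\sigma_i$ exceeds $10/13$;

(C) two of the $\sigma_i$ exceed $1/3$, and their sum exceeds $1-\kappa$.

Suppose that (A) fails. In case (i), the $\sigma_i$ below $\kappa$ have sum below $\kappa$, as one sees by adding them one at a time. The others exceed $1/3$, so (B) or (C) holds. In case (ii), the $\sigma_i$ below $3/13$ likewise have sum below $3/13$, and the others exceed $6/13$. If there is one of the latter, then (B) holds. If there are two, then the rest have sum below $1/13$, hence below $\kappa$, and (C) holds.

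To pass from ideals to elements, choose a smooth $\omega\ge0$ on $V^\times$, invariant under positive real scalars and compactly supported modulo them, such that $\sum_{\epsilon\in\mathfrak O^\times}\omega(\epsilon\xi)=1$. Then

$$(f'*f'')(\rho)=\sum_{\mathfrak m\in\mathcal J}\ \sum_{\substack{\mu\in\mathfrak m,\ \nu\in\mathfrak m^{-1}\\ \mu\nu=\rho}}f'(\mu\mathfrak m^{-1})f''(\nu\mathfrak m)\omega(\nu).\tag{3.3}$$

**Case (A).** Let $\sigma\in I$ be the subsum, and let $N=x^{\sigma+o(1)}$ be the product of the corresponding $N_i$. Apply (3.3), with $f''$ the convolution of the corresponding $f_i$. Then $\nu$ has size $N$, and $\mu$ may be restricted to have size $x/N$.

By Fourier inversion on the group $V^\times$, the function $W$ is an integral of unitary characters against a measure of total variation $\lesssim1$. This separates $\mu$ from $\nu$. Theorem 2 now gives the required bound, provided that we can write $x^\theta=RBC$ with $R,B,C\ge1$ satisfying (1.4).

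In case (i), take $R=Nx^{-\delta}$ and $C=x^{1/4}$. Then $NB=x^{3/8-\varepsilon+\delta}$, and (1.4) holds.

In case (ii) with $\sigma\le1/13$, take $R=1$ and $C=x^{1/4}$. Then $NB\le x^{19/52+o(1)}$, and (1.4) holds because $19/52<3/8$.

In case (ii) with $3/13\le\sigma\le6/13$, take $R=Nx^{-\delta}$ and $B=1$. Then (1.4) follows from

$$N^2C=Nx^{\theta+\delta}\le x^{1-\varepsilon+\delta+o(1)},\qquad N^2C^5=N^{-3}x^{5\theta+5\delta}\le x^{2-5\varepsilon+5\delta+o(1)}.$$

**Cases (B) and (C).** In each of the one or two long variables, detect roughness by $\sum_{\mathfrak e\mid\mathfrak a,\ \mathfrak e\text{ friable}}\mu_F(\mathfrak e)$. By Lemma 8(b) we may restrict to $|\mathfrak e|\le x^\eta$. Fix these $\mathfrak e$ and all the short variables, and let $\mathfrak f$ be their product. We may assume that $(\mathfrak f,\mathfrak d)=1$, since otherwise $u(\rho;\mathfrak d)=0$.

The sum of $u(b;\mathfrak d)$ over reduced classes $b$ is zero, and the sum of $|u(b;\mathfrak d)|$ is $O(y^2)$. So we need only show that the remaining sum over $\rho\equiv b\bmod\mathfrak d$ is nearly independent of $b$.

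In case (B), by (3.2), it is a sum of an admissible weight over a coset of $\mathfrak f\mathfrak d$. As $|\mathfrak f\mathfrak d|\le x^{9/10}$, Lemma 4(c) applies.

In case (C), we use (3.3) to obtain sums over $\mu\in\mathfrak f\mathfrak m$ and $\nu\in\mathfrak m^{-1}$ with $\mu\nu\equiv b\bmod\mathfrak d$. These variables have sizes $|\mathfrak f|T_1$ and $T_2$, where $|\mathfrak f|T_1T_2\approx x$, and the weight has derivatives $\lesssim1$ after rescaling. Poisson summation in both variables gives Kloosterman sums with coefficients $\lesssim T_1T_2|\mathfrak d|^{-2}$, indexed by $\zeta_1\in(\mathfrak d\mathfrak f\mathfrak m)^*$ and $\zeta_2\in(\mathfrak d\mathfrak m^{-1})^*$.

The terms with $\zeta_1\zeta_2=0$ are independent of $b$. In the other terms, rapid decay restricts $\zeta_1$ and $\zeta_2$ to sizes at most $x^\eta/(|\mathfrak f|T_1)$ and $x^\eta/T_2$. By Lemma 4(a) there are $\lesssim x^\eta|\mathfrak d|/T_2$ choices of $\zeta_2$, and $\lesssim x^\eta|\mathfrak d|/(|\mathfrak g|T_1)$ choices of $\zeta_1$ giving conductor $\mathfrak d\mathfrak g^{-1}$. By Lemma 7 these terms contribute $O(x^{3\eta}|\mathfrak d|^{1/2})$. Summing over $\mathfrak d$ and the fixed variables gives $O(x^{15/16+2\kappa})$, which is negligible.

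This proves (3.1), and so Theorem 2 implies Theorem 1. ∎

## 4. Some lemmas on lattices and averaging operators

Let $G=SL_2(V)$ act on row vectors, and fix a Haar measure on $G$. Let $\mathcal K$ be the standard maximal compact subgroup. Then $G/\mathcal K$ is a product of hyperbolic spaces of dimensions $d_v+1$. We write $|w|_v$ for the Euclidean norm on $F_v^2$, and $\|h\|_v$ for the operator norm. The distance between $g\mathcal K$ and $gh\mathcal K$ in the factor at $v$ is $2\log\|h\|_v$.

Put $w\wedge p=w_1p_2-w_2p_1$. For $w,p\in F^2$ with $w\neq0$, and $g\in G$, define $t_g(w,p)\in V$ by the orthogonal decomposition, at each place,

$$pg=t_g(w,p)\,wg+p^\perp,\qquad|p^\perp|_v=|w\wedge p|_v/|wg|_v.\tag{4.1}$$

This coordinate depends only on $g\mathcal K$. For $s\in F$ and $\gamma\in SL_2(F)$, we have

$$t_g(w,p+sw)=t_g(w,p)+s,\qquad t_{\gamma g}(w,p)=t_g(w\gamma,p\gamma).\tag{4.2}$$

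Multiplying (4.1) by $h\in G$ and projecting onto $wgh$ gives

$$|t_{gh}(w,p)-t_g(w,p)|_v\le\frac{|w\wedge p|_v\,\|h\|_v}{|wg|_v\,|wgh|_v}.\tag{4.3}$$

Fix fractional ideals $\mathfrak a_1,\mathfrak a_2$, and put $L=\mathfrak a_1\oplus\mathfrak a_2$ and $L_{\mathfrak q}=\mathfrak q\mathfrak a_1\oplus\mathfrak a_2$. Let $\Gamma$ be the stabiliser of $L$ in $SL_2(F)$, and $\Gamma_{\mathfrak q}$ the stabiliser of $L_{\mathfrak q}$ in $\Gamma$. We write $\|f\|_{\mathfrak q}$ for the norm in $L^2(\Gamma_{\mathfrak q}\backslash G)$, taken with the fixed Haar measure.

For $X\ge1$, consider the product of the balls of radius $1+n^{-1}\log X$ about the origin of $G/\mathcal K$. It has volume $\asymp X$. Let $\varpi_X$ be the uniform probability density on its preimage in $G$, and put

$$\mathcal A_Xf(g)=\int_Gf(gh)\varpi_X(h)\,dh.$$

**Lemma 9.** *Let $f\in L^2(\Gamma_{\mathfrak q}\backslash G/\mathcal K)$.*

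(a) *If $f$ has mean zero, then $\|\mathcal A_Xf\|_{\mathfrak q}\ll X^{-1/3}\|f\|_{\mathfrak q}$, uniformly in $\mathfrak q$.*

(b) *Let $1\le C\le x$, $1<|\mathfrak q|\ll C^2$ and $g_0=\operatorname{diag}(C^{-1/2n},C^{1/2n})$. Then*

$$\mathcal A_{C^2}f(g_0)\ll x^{o(1)}|\mathfrak q|^{-1/2}\|f\|_{\mathfrak q}.$$

(c) *Let $w\in V^2$ be non-zero at every place. With respect to $\varpi_{X_1}*\varpi_{X_2}$, there is a set of $h$ of measure $\gg(X_1X_2)^{-1}$ on which $|wh|_v\asymp(X_1X_2)^{-1/2n}|w|_v$ for all $v$.*

*Proof.* (a) The group $\Gamma_{\mathfrak q}$ is a congruence subgroup. Its continuous spectrum is tempered, and its residual spectrum consists of the constants. By [1], on functions of mean zero the Laplacian at $v$ therefore has spectrum in $[d_v^2(1/4-\vartheta^2),\infty)$, where $\vartheta=7/64$. The corresponding spherical functions are $O((1+r)e^{-d_v(1/2-\vartheta)r})$ at distance $r$. Averaging over the balls shows that $\mathcal A_X$ has norm $\ll X^{\vartheta-1/2}(\log2X)^n\ll X^{-1/3}$ on these functions.

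(b) By unfolding and the Cauchy–Schwarz inequality,

$$|\mathcal A_{C^2}f(g_0)|^2\le\|f\|_{\mathfrak q}^2\sum_{\gamma\in\Gamma_{\mathfrak q}}(\varpi_{C^2}*\varpi_{C^2})(g_0^{-1}\gamma g_0).\tag{4.4}$$

Two hyperbolic balls of radius $r$, with centres at distance $s$, intersect within distance $r-s/2+O(1)$ of the midpoint of their centres. Split the sum into $\lesssim1$ ranges $\|g_0^{-1}\gamma g_0\|_v\asymp T_v$, where $1\le T_v\ll C^{2/n}$, and put $T=\prod T_v^{d_v}\ll C^2$. Each summand in such a range is then $O(C^{-2}T^{-1})$.

The entries of $\gamma$ satisfy $\gamma_{11},\gamma_{22}\in\mathfrak O$, $\gamma_{12}\in\mathfrak a_1^{-1}\mathfrak a_2$ and $\gamma_{21}\in\mathfrak q\mathfrak a_1\mathfrak a_2^{-1}$, together with

$$|\gamma_{11}|_v,\ |\gamma_{22}|_v,\ C^{1/n}|\gamma_{12}|_v,\ C^{-1/n}|\gamma_{21}|_v\ll T_v.$$

By Lemma 4(a) there are $O(T^2/|\mathfrak q|)$ choices of the off-diagonal entries with $\gamma_{12}\gamma_{21}\ne0$. For each, $\gamma_{11}\gamma_{22}=1+\gamma_{12}\gamma_{21}$ is non-zero, being $1$ modulo $\mathfrak q$. The divisor bound and Lemma 4(b) leave $x^{o(1)}$ choices of the diagonal entries.

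If $\gamma_{12}\gamma_{21}=0$, the diagonal entries are units, and there are $\lesssim1+T/C+TC/|\mathfrak q|$ matrices. Each range thus contributes to the sum in (4.4) at most

$$x^{o(1)}C^{-2}\big(T/|\mathfrak q|+1+C/|\mathfrak q|\big)\ll x^{o(1)}|\mathfrak q|^{-1}.$$

(c) It suffices to treat one density $\varpi_X$ and apply the result twice. By $\mathcal K$-invariance we may assume that $w_1=0$. Then $|w|_v^2/|wh|_v^2$ is the height of $h\mathcal K$ in the upper half-space at $v$. The ball defining $\varpi_X$ contains a ball of radius $1$ centred at height $X^{1/n}$, which gives the claim. ∎

Call $w\in L$ *primitive* if $w_1\mathfrak a_1^{-1}+w_2\mathfrak a_2^{-1}=\mathfrak O$. In that case $L/\mathfrak Ow$ is torsion-free, so that

$$L=\mathfrak Ow\oplus\mathfrak a_1\mathfrak a_2\widetilde w\quad\text{for some }\widetilde w\in F^2\text{ with }w\wedge\widetilde w=1.\tag{4.5}$$

For $Y>0$ and a constant $A_2$, let $\mathcal W(g)$ be the set of primitive $w$ such that $\mathcal L^{-A_2}\le|wg|_vY^{-1/2n}\le\mathcal L^{A_2}$ for all $v$.

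**Lemma 10.** *We have $\#\mathcal W(g)\lesssim1+Y$ for all $g$, and $\int_{\Gamma\backslash G}\#\mathcal W(g)\,dg\lesssim Y$.*

*Proof.* Fix $w\in\mathcal W(g)$. For $w'\in\mathcal W(g)$, the element $w\wedge w'\in\mathfrak a_1\mathfrak a_2$ has size at most $Y$. It determines $w'$ modulo $\mathfrak Ow$, and $t_g(w,w')$ has size at most $1$. Lemma 4(a) now gives the first bound.

By (4.5), $\Gamma$ is transitive on primitive vectors. Unfolding shows that the integral is a constant multiple of the Lebesgue measure of the region in $V^2$ that defines $\mathcal W$. This gives the second bound. ∎

## 5. First steps in the proof of Theorem 2

In this section and the next we assume the hypotheses of Theorem 2. We may also assume that each $\lambda_i$ is supported on ideals coprime to $a$. We first dispose of small moduli, and then apply the dispersion method.

**Lemma 11.** *For each fixed $j$,*

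$$\sum_{\substack{|\mathfrak d|\le8x^{1/2-\eta}\\(\mathfrak d,a)=1}}\tau(\mathfrak d)^j\Big|\sum_{\mu,\nu}\alpha(\mu)\beta(\nu)u(\mu\nu;\mathfrak d)\Big|\lesssim xy^{-1/2}.$$

*Proof.* By orthogonality, $u$ is a sum over characters whose conductor $\mathfrak f$ has $|\mathfrak f|>y$. Write $\mathfrak d=\mathfrak e\mathfrak f$, use $\varphi(\mathfrak d)\ge\varphi(\mathfrak e)\varphi(\mathfrak f)$, and absorb the condition $(\mu\nu,\mathfrak e)=1$ into $\alpha$ and $\beta$.

Choose $c\in\mathfrak m$ with $c\mathfrak m^{-1}$ coprime to every ideal of norm at most $x$. Then $\chi(\mu\nu)=\chi(\mu/c)\chi(c\nu)$. Since $\tau(\mathfrak f)^j\ll|\mathfrak f|^{\eta/2}$, the Cauchy–Schwarz inequality and Lemma 6 bound the sum by

$$\lesssim\max_{y\le Q\le8x^{1/2-\eta}}Q^{\eta/2-1}(Q+M^{1/2})(Q+N^{1/2})x^{1/2}.$$

This is $\ll xy^{-1/2}$, because $M,N\ge x^\delta$ by (1.4). ∎

In (1.5), write the arguments of $\lambda_1,\lambda_2,\lambda_3$ as $\mathfrak r_0$, $\mathfrak b_0\mathfrak b$, $\mathfrak c_0\mathfrak c$, where $\mathfrak b_0,\mathfrak c_0$ are friable and $\mathfrak b,\mathfrak c$ are rough. By Lemma 8(c) we may assume that $|\mathfrak b_0\mathfrak c_0|\le x^\eta$. Put $\iota=(\mathfrak r_0,\mathfrak b_0,\mathfrak c_0)$ and $\mathfrak r=\mathfrak r_0\mathfrak b_0\mathfrak c_0$.

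We restrict to dyadic ranges and, changing notation, write them as $|\mathfrak r|\sim R$, $|\mathfrak b|\sim B$, $|\mathfrak c|\sim C$. The last two inequalities in (1.4) still hold, and $R\le Nx^{-\delta/2}$. By Lemma 11 we may assume that $RBC>x^{1/2-\eta}$. Define

$$K=\frac NR,\qquad J=\frac M{RB^2C},\qquad P=N^2B^2C,\qquad Y=\frac{C^2}{KJ^2},\qquad X=\frac P{YC^2}.\tag{5.1}$$

Then $K\ge x^{\delta/2}$ and $RBC\le Mx^{-\delta}$. Moreover,

$$PJ=Kx,\qquad\frac JK\ge x^\delta,\qquad Y=\frac{K(RBC)^4}{x^2}\ge x^{-4\eta},\qquad X=\frac{K^3x^2}{N^2B^2C^5}\ge K^3x^\delta.\tag{5.2}$$

Choose an admissible $\psi\ge0$ with $\psi(\mu/M^{1/n})\ge1$ on the support of $\alpha$. Put

$$\Delta_\iota(\rho)=\sum_{\mathfrak b,\mathfrak c}\lambda_2(\mathfrak b_0\mathfrak b)\lambda_3(\mathfrak c_0\mathfrak c)\Big(1_{\mathfrak r\mathfrak b\mathfrak c\mid\rho-a}-\frac1{|\mathfrak b\mathfrak c|}\Big),$$

$$\mathcal D=\sum_\iota\sum_{\mu\in\mathfrak m}\psi(\mu/M^{1/n})\Big|\sum_{\nu:\ \mathfrak r\mid\mu\nu-a}\beta(\nu)\Delta_\iota(\mu\nu)\Big|^2.$$

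**Lemma 12.** *Theorem 2 follows if $\mathcal D\lesssim Kxz^{-1/2}$ in each of these ranges.*

*Proof.* Let $\mathfrak q=\mathfrak b\mathfrak c$. Since $\mathfrak q$ is rough, every conductor in (1.3) for the modulus $\mathfrak r\mathfrak q$ divides $\mathfrak r$. Also $\varphi(\mathfrak r\mathfrak q)=\varphi(\mathfrak r)|\mathfrak q|(1+O(\mathcal L/z))$. Hence

$$u(\rho;\mathfrak r\mathfrak q)=1_{\mathfrak r\mid\rho-a}\Big(1_{\mathfrak r\mathfrak q\mid\rho-a}-\frac1{|\mathfrak q|}\Big)+\frac{u(\rho;\mathfrak r)}{|\mathfrak q|}+O\Big(\frac{y^2}{\varphi(\mathfrak r\mathfrak q)}\Big(\frac{\mathcal L}z+1_{(\rho,\mathfrak q)\ne1}\Big)\Big).$$

The error term contributes negligibly, since $\lesssim x/z$ elements of size $x$ share a factor with $\mathfrak q$. The second term is covered by Lemma 11. There are $\lesssim R$ indices $\iota$, so by the Cauchy–Schwarz inequality the first term contributes $\lesssim(RM\mathcal D)^{1/2}$. This is negligible, as $RMK=x$. ∎

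We next introduce the mean square that controls $\mathcal D$. Let $L$ be as in Section 4, and let $\mathfrak h$ be another fixed fractional ideal. From now on $k$ denotes a non-zero element of $\mathfrak h\mathfrak a_1\mathfrak a_2$ of size at most $K$, and $\mathfrak k=k(\mathfrak h\mathfrak a_1\mathfrak a_2)^{-1}$. For primitive $w$ and $\phi\in C_c^\infty(V)$, put

$$\Theta_{\mathfrak c}(w,k;\phi,g)=\sum_{\substack{p\in\mathfrak hL_{\mathfrak c}\\ w\wedge p=k}}\phi\Big(\frac{t_g(w,p)}{J^{1/n}}\Big)-\frac J{\operatorname{vol}(V/\mathfrak h\mathfrak c)}\int_V\phi\tag{5.3}$$

if $\mathfrak c$ is coprime to both $w_1\mathfrak a_1^{-1}$ and $\mathfrak k$, and put $\Theta_{\mathfrak c}=0$ otherwise. By (4.5), the solutions of $w\wedge p=k$ in $\mathfrak hL$ form a coset of $\mathfrak hw$. By the coprimality condition, the vectors $p$ in (5.3) form a coset of $\mathfrak h\mathfrak cw$.

Given coefficients $|\lambda'(\mathfrak c)|\le1$ and uniformly admissible functions $\phi_{w,k}$, put

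$$\Theta=\sum_{|\mathfrak c|\sim C}\lambda'(\mathfrak c)\Theta_{\mathfrak c},\qquad\mathcal U=\sum_w\sum_k|\Theta(w,k;\phi_{w,k},g_0)|^2.\tag{5.4}$$

Here $g_0$ is as in Lemma 9(b), and $w$ runs over primitive vectors with $|wg_0|_v\approx P^{1/2n}$ for all $v$.

**Lemma 13.** *For some such $\lambda'$ and $\phi_{w,k}$, and some $\mathfrak a_1,\mathfrak a_2,\mathfrak h$ in a finite set depending only on $F$ and $\mathfrak m$,*

$$\mathcal D\lesssim Kxz^{-1/2}+x^{2\eta}(P\,\mathcal U)^{1/2}.$$

*Proof.* Expanding the square gives a sum over quadruples $(\iota,\mu,\nu_1,\nu_2)$ with $\mathfrak r\mid\mu\nu_j-a$ for $j=1,2$. The ideals $\mu\mathfrak m^{-1}$ and $\mathfrak n_j=\nu_j\mathfrak m$ are coprime to $\mathfrak r$, so $\nu_2-\nu_1\in\mathfrak r\mathfrak m^{-1}$. When $\nu_1\ne\nu_2$, put $\mathfrak k=a(\nu_2-\nu_1)\mathfrak m\mathfrak r^{-1}$.

With all its terms taken in absolute value, a quadruple contributes

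$$\lesssim\prod_{j=1,2}\big(\tau(\mu\nu_j)\tau(\mu\nu_j-a)\big)^{O(1)}.$$

Given $\iota$, $\mu$ and either $\nu_j$, there are $\lesssim K$ choices of the other. By the arithmetic–geometric mean inequality, any fixed power of this majorant therefore has sum $\lesssim Kx$.

Call a quadruple *exceptional* if $\nu_1=\nu_2$, or if $\mathfrak k$ has a prime factor $\mathfrak p$ with $|\mathfrak p|>z$ that divides $\mathfrak n_1$ or $\mu\nu_1-a$. For given $(\iota,\mu,\nu_1)$ there are $O(\mathcal L)$ possible $\mathfrak p$. Each allows $\lesssim K/z$ values of $\nu_2\neq\nu_1$, by Lemma 4(a). Hence there are $\lesssim Kx/z$ exceptional quadruples. By the Cauchy–Schwarz inequality, any collection of their terms contributes $\lesssim Kxz^{-1/2}$.

We now make three reductions. First, we discard the terms with $\nu_1=\nu_2$ or $(\mathfrak n_1,\mathfrak n_2)\ne1$. These are exceptional, because $\mathfrak n_1$ is rough and coprime to $\mathfrak r$.

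Secondly, we discard the constant part of $\overline{\Delta_\iota(\mu\nu_2)}$. To justify this, sum $\psi(\mu/M^{1/n})\Delta_\iota(\mu\nu_1)$ over the relevant coset of $\mathfrak r\mathfrak m$. If $(\mathfrak b\mathfrak c,\mathfrak n_1)=1$, the indicator selects one coset of $\mathfrak r\mathfrak b\mathfrak c\mathfrak m$, and Lemma 4(c) shows that it cancels against $1/|\mathfrak b\mathfrak c|$. For the other $\mathfrak b,\mathfrak c$ the indicator vanishes, and $\sum1/|\mathfrak b\mathfrak c|\lesssim1/z$. What remains of $\overline{\Delta_\iota(\mu\nu_2)}$ is a sum of indicators $1_{\mathfrak r\mathfrak q\mid\mu\nu_2-a}$, with coefficients at most $\tau(\mathfrak q)$. Here $|\mathfrak q|\asymp BC$ and $(\mathfrak q,a\mathfrak n_2)=1$.

Thirdly, we discard the terms of $\Delta_\iota(\mu\nu_1)$ with $(\mathfrak b\mathfrak c,\mathfrak n_1\mathfrak q\mathfrak k)\ne1$. For these again $\sum1/|\mathfrak b\mathfrak c|\lesssim1/z$. If the indicator in such a term is non-zero, then a common prime $\mathfrak p$ divides $\mu\nu_1-a$, and so does not divide $\mathfrak n_1$. If $\mathfrak p\mid\mathfrak q$, then $\mathfrak p\mathfrak r\mid\mu(\nu_2-\nu_1)$, whence $\mathfrak p\mid\mathfrak k$. Thus $\mathfrak p\mid\mathfrak k$ in every case, and the quadruple is exceptional.

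We are left with a sum over $\iota,\nu_1,\nu_2,\mathfrak q,\mathfrak b$, with $(\mathfrak n_1\mathfrak q,\mathfrak n_2\mathfrak b)=1$ and coefficients $O(x^{o(1)})$, of the expressions

$$\sum_{(\mathfrak c,\,\mathfrak n_1\mathfrak q\mathfrak k)=1}\lambda_3(\mathfrak c_0\mathfrak c)\sum_{\mu:\ \mathfrak r\mathfrak q\mid\mu\nu_2-a}\psi(\mu/M^{1/n})\Big(1_{\mathfrak r\mathfrak b\mathfrak c\mid\mu\nu_1-a}-\frac1{|\mathfrak b\mathfrak c|}\Big).\tag{5.5}$$

Write $\mathfrak r=r\mathfrak j_0$, $\mathfrak q=q\mathfrak j_1$ and $\mathfrak b=b\mathfrak j_2$ as in (2.1). At the cost of a factor $O(x^\eta)$, fix $\mathfrak c_0,\mathfrak j_0,\mathfrak j_1,\mathfrak j_2$. Let $\lambda'(\mathfrak c)=\lambda_3(\mathfrak c_0\mathfrak c)$ for rough $\mathfrak c$, and $\lambda'(\mathfrak c)=0$ otherwise. Put

$$\mathfrak a_1=(\mathfrak m\mathfrak j_1)^{-1},\qquad\mathfrak a_2=(\mathfrak m\mathfrak j_2)^{-1},\qquad\mathfrak h=\mathfrak m\mathfrak j_0\mathfrak j_1\mathfrak j_2,$$

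$$w=(\nu_1q,\ \nu_2b),\qquad k=\frac{a(\nu_2-\nu_1)}r,\qquad p=\Big(\frac{\mu\nu_1-a}{rb},\ \frac{\mu\nu_2-a}{rq}\Big).$$

Then $w_1\mathfrak a_1^{-1}=\mathfrak n_1\mathfrak q$ and $w_2\mathfrak a_2^{-1}=\mathfrak n_2\mathfrak b$, so $w$ is primitive. Its coordinates have sizes $NBC$ and $NB$, so $|wg_0|_v\approx P^{1/2n}$. The two definitions of $\mathfrak k$ agree.

We have $p=\mu w/(rbq)-p_0$, where $p_0=(a/(rb),a/(rq))$. Hence $\mu\mapsto p$ is a bijection from $F$ onto the line $w\wedge p=k$. The two divisibility conditions in (5.5) say exactly that $p\in\mathfrak hL_{\mathfrak c}$. Conversely, $p\in\mathfrak hL_{\mathfrak c}$ implies that $\mu\nu_1,\mu\nu_2\in\mathfrak O$, and hence that $\mu\in\mathfrak m$, since $\mathfrak n_1+\mathfrak n_2=\mathfrak O$.

By (4.2), $\psi(\mu/M^{1/n})=\phi(t_{g_0}(w,p)/J^{1/n})$, where

$$\phi(s)=\psi\Big(rbq\,M^{-1/n}\big(J^{1/n}s+t_{g_0}(w,p_0)\big)\Big).$$

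Here $rbq$ has size $M/J$, and $t_{g_0}(w,p_0)$ has size at most $J/x$. Thus $\phi$ is admissible. Since $\mathfrak r\mathfrak q\mathfrak b\mathfrak m=rbq\,\mathfrak h$, Lemma 4(c) identifies the subtracted term in (5.5) with that in (5.3). So (5.5) equals $\Theta(w,k;\phi,g_0)+O(x^{-50})$.

There are $\lesssim P$ vectors $w$. By the divisor bound, each arises from $x^{o(1)}$ choices of $(\mathfrak q,\nu_1,\mathfrak b,\nu_2)$, and each of these allows $x^{o(1)}$ choices of $\iota$, since $\mathfrak r\mid(\nu_2-\nu_1)\mathfrak m$. For each $(w,k)$, let $\phi_{w,k}$ be that one of the functions $\phi$ which maximises $|\Theta|$. The lemma now follows from the Cauchy–Schwarz inequality. ∎

## 6. Completion of the proof of Theorem 2

We shall majorise $\mathcal U$ by averages of automorphic functions, and estimate their means and their $L^2$ norms. Define $\mathcal W(g)$ with the value of $Y$ in (5.1), and with $A_2$ sufficiently large.

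Choose an admissible $\phi_0$ that equals $1$ at every point within distance $x^{-\delta/2n}$ of the support of any $\phi_{w,k}$. For $\xi\in V$, put $\phi_\xi(s)=\phi_0(s)\mathrm e(\operatorname{Tr}\xi s)$. For $|\mathfrak c|,|\mathfrak c'|\sim C$, let

$$\Phi_{\mathfrak c,\mathfrak c'}(g)=\sum_{w\in\mathcal W(g)}\sum_k\Theta_{\mathfrak c}(w,k;\phi_\xi,g)\,\overline{\Theta_{\mathfrak c'}(w,k;\phi_\xi,g)}.$$

In this section $\mathfrak q$ denotes the least common multiple of $\mathfrak c$ and $\mathfrak c'$, so that $\Gamma_{\mathfrak q}=\Gamma_{\mathfrak c}\cap\Gamma_{\mathfrak c'}$. The coprimality of $\mathfrak c$ and $w_1\mathfrak a_1^{-1}$ is equivalent to $\mathfrak Ow+L_{\mathfrak c}=L$. It follows from this and (4.2) that $\Phi_{\mathfrak c,\mathfrak c'}$ is a function on $\Gamma_{\mathfrak q}\backslash G/\mathcal K$. It is bounded, by Lemma 10. Let $m_{\mathfrak c,\mathfrak c'}$ be its mean value.

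**Lemma 14.** *We have $\sum_{\mathfrak c,\mathfrak c'}|m_{\mathfrak c,\mathfrak c'}|\lesssim\langle\xi\rangle^{2n}YKJ$.*

*Proof.* The stabiliser of $w$ in $G$ consists of the maps $p\mapsto p+s(w\wedge p)w$ with $s\in V$, and it meets $\Gamma_{\mathfrak q}$ in a cocompact lattice. Left multiplication of $g$ by such a map fixes $wg$ and adds $sk$ to $t_g(w,p)$. Note that $k$ is invertible in $V$.

Unfolding the sum over each $\Gamma_{\mathfrak q}$-orbit of $w$, we may therefore replace $\Theta_{\mathfrak c}\overline{\Theta_{\mathfrak c'}}$ by its mean over all translations of $t_g$. As a function of the translation, $\Theta_{\mathfrak c}$ is periodic modulo $\mathfrak h\mathfrak c$ and has mean zero. Put $\mathfrak g=(\mathfrak c,\mathfrak c')$. Fourier expansion bounds the mean of the product by

$$\ll\frac{J^2}{C^2}\sum_{0\ne\zeta\in(\mathfrak h\mathfrak g)^*}|\widehat{\phi_\xi}(J^{1/n}\zeta)|^2\lesssim\langle\xi\rangle^{2n}\frac{J|\mathfrak g|}{C^2}.$$

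Here we used $\widehat{\phi_\xi}(\zeta)\lesssim\langle\xi\rangle^n\langle\zeta\rangle^{-n}$ and Lemma 4(a).

There are $\lesssim K$ values of $k$, and $\#\mathcal W(g)$ has mean $\lesssim Y$ by Lemma 10. Since $\sum_{\mathfrak c,\mathfrak c'}|\mathfrak g|\lesssim C^2$, the lemma follows. ∎

**Lemma 15.** *Uniformly in $\xi$, we have $\sum_{\mathfrak c,\mathfrak c'}\|\Phi_{\mathfrak c,\mathfrak c'}\|_{\mathfrak q}^2\ll x^{o(1)}C^4(1+Y^{-1})$.*

*Proof.* Let $\mathcal P(\mathfrak c)$ be the set of $\mathfrak O$-submodules $L'\subset L$ with $L/L'\cong\mathfrak O/\mathfrak c$. It has $\lesssim C$ elements. Fix $g$, and for $w\in\mathcal W(g)$ put

$$\Pi(w,k)=\{p\in\mathfrak hL:\ w\wedge p=k,\ \ t_g(w,p)/J^{1/n}\in\operatorname{supp}\phi_0\}.$$

This set has $\lesssim J$ elements. For $L'\in\mathcal P(\mathfrak c)$, let

$$N_{L'}(w,k)=\big(\#(\Pi(w,k)\cap\mathfrak hL')+J/C\big)\,1_{(\mathfrak c,\mathfrak k)=1}.$$

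For $\gamma\in\Gamma$, it follows from (4.2) that

$$\Phi_{\mathfrak c,\mathfrak c'}(\gamma g)\lesssim\sum_{w\in\mathcal W(g)}\sum_kN_{L_{\mathfrak c}\gamma}(w,k)\,N_{L_{\mathfrak c'}\gamma}(w,k).$$

The map $\gamma\mapsto(L_{\mathfrak c}\gamma,L_{\mathfrak c'}\gamma)$ embeds $\Gamma_{\mathfrak q}\backslash\Gamma$ in $\mathcal P(\mathfrak c)\times\mathcal P(\mathfrak c')$. Squaring, and summing over $\gamma$, $\mathfrak c$ and $\mathfrak c'$, we obtain

$$\sum_{\mathfrak c,\mathfrak c'}\|\Phi_{\mathfrak c,\mathfrak c'}\|_{\mathfrak q}^2\lesssim\int_{\Gamma\backslash G}\ \sum_{w,w'\in\mathcal W(g)}\ \sum_{k,k'}H^2\,dg,\tag{6.1}$$

where

$$H=\sum_{|\mathfrak c|\sim C}\ \sum_{L'\in\mathcal P(\mathfrak c)}N_{L'}(w,k)\,N_{L'}(w',k').$$

Suppose that $(\mathfrak c,\mathfrak k)=1$ and $p\in\Pi(w,k)$. Then $p\notin\mathfrak p\mathfrak hL$ for each prime $\mathfrak p\mid\mathfrak c$. Hence $p$ lies in $\mathfrak hL'$ for at most one $L'\in\mathcal P(\mathfrak c)$. The terms of $H$ that involve a factor $J/C$ therefore total $\lesssim J^2$.

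If $p\in\Pi(w,k)$ and $p'\in\Pi(w',k')$ both lie in $\mathfrak hL'$, then $p\wedge p'\in\mathfrak c\mathfrak h^2\mathfrak a_1\mathfrak a_2$. By (4.1), this determinant has size at most $x^{O(1)}$. Unless it vanishes, it allows only $x^{o(1)}$ choices of $\mathfrak c$. Thus

$$H\ll x^{o(1)}(J^2+CZ),\tag{6.2}$$

where $Z$ is the number of pairs $(p,p')\in\Pi(w,k)\times\Pi(w',k')$ with $p\wedge p'=0$.

Since $K/Y\le J$ by (5.2), the decomposition (4.1) gives, at every place,

$$|p\wedge p'-t_g(w,p)\,t_g(w',p')\,(w\wedge w')|_v\lesssim(JK)^{1/n}.$$

Both coordinates $t_g$ have size $J$. If $w\wedge w'\ne0$, then $|w\wedge w'|_v\gg1$ at some place. As $J\ge Kx^\delta$, it follows that $Z=0$ in this case.

If $w\wedge w'=0$, then $w'=\epsilon w$ for one of $\lesssim1$ units $\epsilon$. The equation $p\wedge p'=0$ now forces $p'=k'p/(\epsilon k)$. Two possible values of $p$ differ by $sw$, where $s$ has size at most $J$, and both $s$ and $sk'/k$ lie in $\mathfrak h$. Hence $s\in\mathfrak h\mathfrak k(\mathfrak k,\mathfrak k')^{-1}$. Since $|\mathfrak k|\le J$, Lemma 4(a) gives $Z\lesssim J|(\mathfrak k,\mathfrak k')|/|\mathfrak k|$. The same bound holds with $\mathfrak k$ and $\mathfrak k'$ interchanged. Multiplying the two, and using Lemma 4(b), we find that

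$$\sum_{k,k'}Z^2\lesssim J^2\sum_{|\mathfrak k|,|\mathfrak k'|\lesssim K}\frac{|(\mathfrak k,\mathfrak k')|^2}{|\mathfrak k||\mathfrak k'|}\lesssim J^2K.\tag{6.3}$$

By (6.2), (6.3) and Lemma 10, the right-hand side of (6.1) is

$$\ll x^{o(1)}\big(Y(1+Y)K^2J^4+YKC^2J^2\big).$$

Since $YKJ^2=C^2$, this is the required bound. ∎

**Lemma 16.** *We have $\mathcal U\ll PJ^2x^{3\eta-\delta/3}$.*

*Proof.* Let $w$ occur in (5.4), and recall that $C^2X=P/Y$. Suppose that $h$ lies in the support of $\varpi_{C^2}*\varpi_X$, and that $w\in\mathcal W(g)$, where $g=g_0h$. Then $\|h\|_v\ll(P/Y)^{1/2n}$.

By (4.2), the difference $t_{g_0}(w,p)-t_g(w,p)$ is the same for all $p$ with $w\wedge p=k$. By (4.3) it has size at most $K/Y\le Jx^{4\eta-\delta}$. Consequently

$$\Theta(w,k;\phi_{w,k},g_0)=\Theta(w,k;\phi,g),$$

where $\phi$ is a translate of $\phi_{w,k}$ satisfying $\phi=\phi\phi_0$. Now $\phi=\int_V\widehat\phi(\xi)\phi_\xi\,d\xi$ and $\widehat\phi(\xi)\lesssim\langle\xi\rangle^{-4n}$. By linearity and the Cauchy–Schwarz inequality,

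$$|\Theta(w,k;\phi_{w,k},g_0)|^2\lesssim\int_V\langle\xi\rangle^{-4n}|\Theta(w,k;\phi_\xi,g)|^2\,d\xi.$$

By Lemma 9(c), the set of $h$ just considered has measure $\gg Y/P$. We integrate over this set, sum over $w$ and $k$, and extend the sum to all $w\in\mathcal W(g)$ by positivity. This gives

$$\mathcal U\lesssim\frac PY\int_V\langle\xi\rangle^{-4n}\sum_{\mathfrak c,\mathfrak c'}\big|\mathcal A_{C^2}\mathcal A_X\Phi_{\mathfrak c,\mathfrak c'}(g_0)\big|\,d\xi.\tag{6.4}$$

We have $C^2=YKJ^2\ge x^\delta$, so that $1<|\mathfrak q|\ll C^2$. Lemma 9(a) and (b), applied to $\Phi_{\mathfrak c,\mathfrak c'}-m_{\mathfrak c,\mathfrak c'}$, show that

$$\mathcal A_{C^2}\mathcal A_X\Phi_{\mathfrak c,\mathfrak c'}(g_0)=m_{\mathfrak c,\mathfrak c'}+O\big(x^{o(1)}X^{-1/3}|\mathfrak q|^{-1/2}\|\Phi_{\mathfrak c,\mathfrak c'}\|_{\mathfrak q}\big).$$

Also $\sum_{\mathfrak c,\mathfrak c'}|\mathfrak q|^{-1}\lesssim1$. By Lemmas 14 and 15 and the Cauchy–Schwarz inequality, (6.4) yields

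$$\mathcal U\ll x^{o(1)}\frac PY\Big(YKJ+X^{-1/3}C^2(1+Y^{-1})^{1/2}\Big)\ll x^{3\eta}PJ^2\Big(\frac KJ+\frac K{X^{1/3}}\Big).$$

By (5.2), the two terms in the last bracket are at most $x^{-\delta}$ and $x^{-\delta/3}$. ∎

**End of the proof of Theorem 2.** By Lemmas 13 and 16, and the identity $PJ=Kx$,

$$\mathcal D\lesssim Kx\big(z^{-1/2}+x^{7\eta/2-\delta/6}\big).$$

As $\eta=\delta/100$, the exponent $7\eta/2-\delta/6$ is negative. The hypothesis of Lemma 12 is therefore satisfied. This proves Theorem 2 and, by Section 3, Theorem 1. ∎
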